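\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\de}{\partial}
\newcommand{\sn}{\operatorname{sn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{example}{Example}
\newtheorem{rmk}{Remark}

\begin{document}

\title[Non-spherical domains with smooth Cheng--Yau solution]{Non-spherical domains whose Cheng--Yau solution is smooth up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 6$ we construct a bounded strictly pseudoconvex domain in $\C^n$ whose boundary is nowhere spherical, although the Cheng--Yau solution of Fefferman's equation extends real analytically across it. Thus an obstruction flat boundary of a domain in $\C^n$ need not be spherical, even when it is simply connected. In Stein manifolds such domains exist for all $n\geq 4$, and the number of their homotopy types in $\C^n$ tends to infinity with $n$. We also prove a rigidity theorem for rotation invariant domains in $\C^3$.
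\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The boundary regularity of complete K\"ahler--Einstein (KE) metrics is a classical subject in complex geometry. Let $D\subset\C^n$, $n\geq2$, be a bounded strictly pseudoconvex domain with smooth boundary. Cheng and Yau \cite{CY} proved that $D$ carries a complete KE metric with potential $-\log u$, where $u>0$ solves Fefferman's equation \cite{Fe}
\begin{equation}\label{feff}
J(u):=(-1)^n\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}=1,\qquad u|_{\de D}=0 .
\end{equation}
For the ball, $u=1-|z|^2$. In general the boundary expansion of $u$ contains logarithms (Lee and Melrose \cite{LM}). Graham \cite{Gr1} showed that they all disappear exactly when one local CR invariant of $\de D$, the \emph{obstruction function}, vanishes. The boundary is then called \emph{obstruction flat}.

A \emph{spherical} hypersurface, that is, one locally CR e\-quiv\-a\-lent to the sphere, is obstruction flat. Such hypersurfaces also bound domains in $\C^n$ other than the ball \cite{BS}. Graham found non-spherical obstruction flat germs, so a converse can only be global. This leads to the following problem (see \cite{CE1,CE2,EXX1}).

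\medskip
\noindent{\bf Problem.} {\em If the Cheng--Yau solution of a bounded strictly pseudoconvex domain $D\subset\C^n$ is smooth up to the boundary, must $\de D$ be spherical?}
\medskip

This is the Monge--Amp\`ere counterpart of Ramadanov's conjecture on the logarithmic term of the Bergman kernel. For $n=2$ the obstruction function is a constant multiple of the boundary value of the coefficient of that term \cite{Gr2}. The available results are affirmative; two of them are the following.

\medskip
\noindent{\bf Theorem A.} (Ebenfelt \cite{Eb}, Curry and Ebenfelt \cite{CE2})
{\em Let $D\subset\C^2$ be a bounded strictly pseudoconvex domain with smooth obstruction flat boundary.

(1) If $\de D$ has a transverse infinitesimal symmetry, then it is spherical.

(2) If $D$ is sufficiently $C^1$-close to the ball, then it is biholomorphic to the ball.}
\medskip

In every dimension, Hirachi, Marugame and Matsumoto \cite{HMM} identified the obstruction flat boundaries with the critical points of the total $Q'$-curvature and proved that the ball is infinitesimally rigid among them. Compact non-spherical obstruction flat CR manifolds are known: Sasakian $\eta$-Einstein manifolds (Takeuchi \cite{Ta}), and circle and sphere bundles over suitable K\"ahler manifolds (Ebenfelt, Xiao and Xu \cite{EXX1,EXX2}). These arise as links of singular points. To our knowledge, no non-spherical example bounding a domain in $\C^n$, or in any Stein manifold, was known.

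Our first main result answers the Problem in the negative.

\begin{theor}\label{main1}
The following facts hold.
\begin{itemize}
\item[(a)] For every $n\geq6$ there is a bounded strictly pseudoconvex domain $D\subset\C^n$, with real analytic boundary diffeomorphic to $S^5\times S^{2n-6}$, such that the Cheng--Yau solution extends real analytically across $\de D$ and no open subset of $\de D$ is spherical.
\item[(b)] For $n=4,5$ there is a relatively compact strictly pseudoconvex domain, with simply connected real analytic boundary, in a smooth affine $n$-fold with trivial canonical bundle, which has the same two properties.
\end{itemize}
\end{theor}

The domain in (a) is a thickening of the tube
$$\Big\{z\in\C^6:\ z_0^2+\dots+z_5^2=1,\ \ |z|^4<\tfrac{125}{2}\Big\}$$
around $S^5$. No other radius gives an obstruction flat tube around $S^5$. Our second result shows that the example is not an isolated accident.

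\begin{theor}\label{main2}
Let $m\geq6$, $m\equiv2\pmod4$ and $n\geq2m+1$. Then $\C^n$ contains a bounded strictly pseudoconvex domain with real analytic, obstruction flat and nowhere spherical boundary which is homotopy equivalent to a closed $m$-manifold of constant curvature. In particular, the number of homotopy types of such domains in $\C^n$ tends to infinity with $n$.
\end{theor}

We do not settle the Problem for domains in $\C^n$ with $n\leq5$, nor for domains diffeomorphic to the ball. Our third result is a step towards a positive answer in these cases. It needs no closeness to the ball.

\begin{theor}\label{main3}
Let $h$ be smooth on $[0,1]$ and positive on $[0,1)$, with $h(1)=0>h'(1)$. Assume that
$$D=\{(z,w)\in\C\times\C^2:\ |z|<1,\ |w|^2<h(|z|^2)\}$$
is strictly pseudoconvex. If $\de D$ is obstruction flat, then $D$ is linearly equivalent to the ball.
\end{theor}

The method comes from the work of Loi, Salis and Zuddas \cite{LSZ} on K\"ahler--Ricci solitons induced by infinite dimensional complex space forms. They describe a radial metric by the profile $\psi(y)$ of its momentum $y$, as in \cite{Ca2,HS}. They then read a geometric property off the signs of the coefficients that a recursion produces at the lower end of the $y$-interval. We do this at the upper end $y=\infty$, for metrics that are radial around a totally real core. There, obstruction flatness becomes the vanishing of one coefficient, and a change of its sign yields an example.

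The ordinary differential equation involved is that of Calabi's tubes \cite{Ca1} (see also \cite{CLM}), in the curved setting used by Stenzel \cite{St} for Ricci flat metrics. The thickening in Lemma \ref{thick} is a case of Calabi's bundle construction \cite{Ca2}, and it has a conformal analogue in \cite{GL}. The point here is that it preserves boundary regularity and allows one to pass from a Stein manifold to $\C^n$.

In Section \ref{radial} we solve \eqref{feff} on radial tubes and compute the obstruction (Proposition \ref{mainprop}). Sections \ref{sec3}, \ref{sec4} and \ref{sec5} contain the proofs of the three theorems. Two lemmata on ordinary differential equations are proved in the appendix.

\section{Radial Cheng--Yau solutions}\label{radial}

Let $M$ be a complex $m$-manifold, $m\geq2$, with a nowhere vanishing holomorphic $m$-form $\Omega$. We compute determinants, and the operator $J$, in local coordinates for which $\Omega=dz_1\wedge\dots\wedge dz_m$. For $u>0$ we have
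\begin{equation}\label{Jdet}
J(u)=u^{m+1}\det\big((-\log u)_{j\bar k}\big).
\end{equation}

\begin{defin}
A \emph{Cheng--Yau solution} of a domain $D\subset M$ is a smooth function $u>0$ on $D$ such that $J(u)=1$ and $g=((-\log u)_{j\bar k})$ is a complete K\"ahler metric.
\end{defin}

The metric $g$ is then KE with Einstein constant $-(m+1)$, so it is unique \cite{CY}. By \eqref{Jdet}, $u$ is unique too. Replacing $\Omega$ by $\chi\Omega$, with $\chi$ holomorphic and nowhere zero, multiplies $u$ by $|\chi|^{2/(m+1)}$.

We use two kinds of models. Each has a radial function $r:M\to[0,r_{\sup})$, with $r^2$ real analytic, and a density $\mu(r)$.

\begin{example}\label{ex1}
For $\kappa=1,0,-1$ let $\sn r=\sinh r,\ r,\ \sin r$, and let $r_{\sup}=\infty,\ \infty,\ \pi/2$, respectively. Put
$$Q_\kappa=\{z\in\C^{m+1}:\ z_0^2+\kappa(z_1^2+\dots+z_m^2)=1\},\qquad \Omega=\frac{dz_1\wedge\dots\wedge dz_m}{z_0},$$
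and define $r$ by
$$\sn^2(r/2)=t:=\kappa(\Im z_0)^2+(\Im z_1)^2+\dots+(\Im z_m)^2 .$$
Let $M$ be the component of $\{r<r_{\sup}\}\subset Q_\kappa$ containing $(1,0,\dots,0)$. Its core $Y=\{r=0\}$ is the sphere, Euclidean space or hyperbolic space. The map $z\mapsto(\Re z/\sqrt{1+\kappa t},\Im z)$ identifies $M$ with $TY$, or with an open disc bundle in $TY$.

The isometry group of $Y$ acts linearly on $M$, preserves $\pm\Omega$ and is transitive on each level set of $r$. For $\kappa=1$ we have $\cosh r=|z|^2$. For $\kappa=-1$ we have $\cos r=|z_0|^2-|z_1|^2-\dots-|z_m|^2$. We set $\mu(r)=\sn^{m-1}r$.
\end{example}

\begin{example}\label{ex2}
Let $M=\{([z],[z'])\in\CP^2\times\CP^2:\ z\cdot z'\neq0\}$, an affine fourfold, and define $r\in[0,\infty)$ by $\cosh r=|z||z'|/|z\cdot z'|$. In the chart $z=(1,a)$, $z'=(1,b)$ put
$$\Omega=(1+a\cdot b)^{-3}\,da_1\wedge da_2\wedge db_1\wedge db_2 .$$
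This form extends to $M$ without zeros. The group $SU(3)$, acting by $(Az,\bar Az')$, preserves $\Omega$ and is transitive on each level set of $r$. The second projection makes $M$ a smooth $\C^2$-bundle over $\CP^2$, with fibre norm $\sinh r$. Here $m=4$, and we set $\mu(r)=16\sinh^3r\cosh r$.
\end{example}

For a smooth even function $f(r)$ with $f''>0$ set
$$y=f'(r),\qquad \psi=f''(r).$$
As in \cite{LSZ}, we regard $\psi$ as a function of $y$.

\begin{lem}\label{detlem}
In both examples $f(r)$ is a K\"ahler potential, and for the associated metric
\begin{equation}\label{det}
\det(f_{j\bar k})=\frac{y^{m-1}\psi}{\mu(r)},\qquad |\de f|^2=\frac{y^2}{\psi}.
\end{equation}
\end{lem}

\begin{proof}
By invariance it suffices to compute at one point of each level set.

In Example \ref{ex1} consider the curve
\begin{equation}\label{curve}
\gamma(\zeta)=\big(\sn'(-i\zeta/2),\ i\sn(-i\zeta/2),\ 0,\dots,0\big),\qquad |\Im\zeta|<r_{\sup}.
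\end{equation}
Along it $r=|\Im\zeta|$ and $dz_1=\frac12z_0\,d\zeta$. At $\gamma(ir)$ the forms $dz_0$ and $\de t$ are multiples of $dz_1$. Hence the complex Hessian of $f$ is diagonal in the coordinates $z_1,\dots,z_m$. Its first entry is $\psi/|z_0|^2$, as one sees by restricting to $\gamma$. The other entries equal $\frac12\,df/dt=y/\sn r$. Both formulas follow.

In Example \ref{ex2} write $f=F(s)$, where
$$s=\log\cosh^2r=\log(1+|a|^2)+\log(1+|b|^2)-\log|1+a\cdot b|^2 .$$
At $a=(\sinh r,0)$, $b=0$, the Hessian of $s$ has determinant $\cosh^{-6}r$. With respect to this Hessian, $|\de s|^2=2\sinh^2r$, and the Hessian of $f$ has the eigenvalues
$$F'=\tfrac12y\coth r\quad\text{(three times)},\qquad F'+2F''\sinh^2r=\tfrac12\psi\cosh^2r .$$
The last one belongs to the direction of $\de s$. This gives \eqref{det}.

In both cases the eigenvalues have positive limits as $r\to0$.
\end{proof}

Fix $R\in(0,r_{\sup})$, and put $D_R=\{r<R\}$ and $L=\mu'/\mu$. Define numbers $a_1,\dots,a_m$ and $L_0,\dots,L_m$ by
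\begin{gather}
L\Big(R-\int_0^x\frac{ds}{1+a_1s+\dots+a_ms^m}\Big)=\sum_{k=0}^mL_kx^k+O(x^{m+1}),\label{defL}\\
a_k=\frac{L_{k-1}}{m+1-k}\qquad(1\leq k\leq m).\label{defa}
\end{gather}
This is a recursion, because $L_k$ involves only $a_1,\dots,a_{k-1}$. The following proposition is the main tool for Theorems \ref{main1} and \ref{main2}.

\begin{prop}\label{mainprop}
The tube $D_R$ has a Cheng--Yau solution $u=u(r)$, with $u'(r)<0$ for $0<r<R$. If $L_m=0$, then $u$ extends real analytically to a neighbourhood of $\overline{D_R}$ and vanishes on $\de D_R$. If $L_m\neq0$, then $u$ is not smooth up to the boundary.
\end{prop}

The proof relies on two lemmata, proved in Appendix \ref{app}.

\begin{lem}\label{exist}
There is an even real analytic function $f$ on $(-R,R)$ such that $f''>0$,
\begin{equation}\label{ode}
y^{m-1}\psi=e^f\mu\quad\text{on }[0,R),
\end{equation}
and $f,y\to+\infty$ as $r\to R$.
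\end{lem}

\begin{lem}\label{analytic}
Let $V(x)$ and $r(x)$ solve, for small $x>0$, the system
\begin{equation}\label{system}
(m+1)(V-1)-x\frac{dV}{dx}=xL(r),\qquad \frac{dr}{dx}=-\frac1V,
\end{equation}
and let $(V,r)\to(1,R)$ as $x\to0^+$. Then
\begin{equation}\label{expan}
V=1+a_1x+\dots+a_mx^m-L_mx^{m+1}\log x+O(x^{m+1}).
\end{equation}
If $L_m=0$, then $V$ and $r$ extend analytically to $x=0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Put $N=m+1$, take $f$ from Lemma \ref{exist}, and set $u=N^{m/N}e^{-f/N}$. Then $u'<0$ for $r>0$, and $J(u)=1$ by \eqref{Jdet}, \eqref{det} and \eqref{ode}. For $r>0$ introduce
\begin{equation}\label{xV}
x=\frac Ny,\qquad V=\frac{N\psi}{y^2}.
\end{equation}
Then $dx/dr=-V$, and \eqref{ode} reads
\begin{equation}\label{ode2}
y^NV=N\mu e^f .
\end{equation}
Its logarithmic derivative with respect to $r$ is $yV-dV/dx=L+y$. This is the first equation of \eqref{system}. Moreover
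\begin{equation}\label{energy}
(y^N)'=N\mu\,(e^f)' .
\end{equation}
By l'H\^opital's rule $y^Ne^{-f}\to N\mu(R)$ as $r\to R$, so $V\to1$. Thus Lemma \ref{analytic} applies.

By \eqref{det}, $|\de f|^2=N/V$ is bounded. Since $f$ tends to infinity with $r\to R$ and the level sets of $r$ are homogeneous, the metric is complete. So $u$ is the Cheng--Yau solution. By \eqref{ode2},
$$u=x\,(\mu/V)^{1/N}.$$
If $L_m=0$, then $x$ is an analytic function of $r$ near $R$ with a simple zero at $R$. Hence the same is true of $u$.

Conversely, assume that $u$ is smooth up to $r=R$. The last formula gives $u(R)=0$ and $u'(R)\neq0$. Then $x=-u/u'$ is a smooth coordinate near $R$, and $V=-dx/dr$ is a smooth function of $x$. Now \eqref{expan} forces $L_m=0$.
\end{proof}

\section{The proof of Theorem \ref{main1}}\label{sec3}

We first raise the dimension. The product $M\times\C^k$ carries the form $\Omega\wedge dw_1\wedge\dots\wedge dw_k$.

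\begin{lem}\label{thick}
Let $D\Subset M$ have a Cheng--Yau solution $u$ which extends real analytically to a neighbourhood of $\overline D$ and vanishes on $\de D$. For $k\geq0$ put
$$D^{(k)}=\{(z,w)\in D\times\C^k:\ |w|^2<u(z)\}.$$
Then $D^{(k)}$ has real analytic strictly pseudoconvex boundary, and its Cheng--Yau solution is $\tilde u=u-|w|^2$.
\end{lem}

\begin{proof}
Let $H(u)$ be the Hermitian matrix in \eqref{feff}. Where $u>0$, the Schur complement of its corner entry is $-ug$. So $H(u)$ has signature $(1,m)$ exactly when $g>0$. Where $u=0$, it has this signature exactly when $du\neq0$ and $-\de\bar\de u$ is positive on $\ker\de u$. Since $J(u)=1$ on $\overline D$, the signature is $(1,m)$ on all of $\overline D$.

Now
$$H(\tilde u)=\begin{pmatrix}u-|w|^2&u_{\bar l}&-w^T\\ u_j&u_{j\bar l}&0\\ -\bar w&0&-I_k\end{pmatrix},$$
and the Schur complement of the block $-I_k$ is $H(u)$. Therefore $J(\tilde u)=1$, and $H(\tilde u)$ has signature $(1,m+k)$ on the closure of $D^{(k)}$. It follows that $\tilde u$ is a defining function, that the boundary is strictly pseudoconvex, and that $-\log\tilde u$ is the potential of a K\"ahler metric $\tilde g$.

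The corner entry of $H(\tilde u)^{-1}$ equals $(1-|\de\log\tilde u|^2_{\tilde g})/\tilde u$, and it is bounded up to the boundary. Hence the proper function $-\log\tilde u$ has bounded gradient, and $\tilde g$ is complete.
\end{proof}

Next we compute $L_m$ in Example \ref{ex1}. Here $L=(m-1)\sn'/\sn$, so we write $L_k=(m-1)c_k$. The function $\sigma=\sn'/\sn$ satisfies $\sigma'=\kappa-\sigma^2$. With $r=r(x)$ as in \eqref{defL}, this becomes
$$(1+a_1x+\dots+a_mx^m)\frac{d\sigma}{dx}=\sigma^2-\kappa .$$
Comparing coefficients and using \eqref{defa}, we obtain
\begin{equation}\label{init}
c_0=c:=\frac{\sn'R}{\sn R},\qquad c_1=d:=c^2-\kappa=\frac1{\sn^2R},
\end{equation}
and, for $1\leq k\leq m-1$,
\begin{equation}\label{rec}
(k+1)c_{k+1}=\sum_{i+j=k}\Big(1-\frac{(m-1)j}{m-i}\Big)c_ic_j .
\end{equation}

\begin{lem}\label{radii}
The following facts hold.
\begin{itemize}
\item[(i)] In Example \ref{ex1} with $\kappa=1$ and $m=5$, we have $L_5=0$ if and only if $\cosh^2R=125/2$.
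\item[(ii)] In Example \ref{ex2}, we have $L_4=0$ for exactly one $R>0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $m=5$ the recursion \eqref{rec} reads
$$2c_2=\tfrac65cd,\quad 3c_3=\tfrac25cc_2,\quad 4c_4=-\tfrac25cc_3-\tfrac43dc_2,\quad 5c_5=-\tfrac65cc_4-3dc_3-\tfrac53c_2^2 .$$
Hence
$$c_2=\tfrac35cd,\quad c_3=\tfrac2{25}c^2d,\quad c_4=-\tfrac1{125}c^3d-\tfrac15cd^2,\quad c_5=\tfrac3{3125}\,c^2d\,(2c^2-125d).$$
Since $c,d>0$ and $c^2/d=\cosh^2R$, the claim follows.

(ii) Write $L(R-s)=\sum l_js^j$. For $m=4$, formulas \eqref{defL} and \eqref{defa} give
$$a_1=\frac{l_0}4,\qquad a_2=\frac{l_1}3,\qquad a_3=\frac{l_2}2-\frac{l_0l_1}{16}.$$
The integral in \eqref{defL} is $x+s_2x^2+s_3x^3+s_4x^4+O(x^5)$, with
$$s_2=-\frac{l_0}8,\qquad s_3=\frac{l_0^2}{48}-\frac{l_1}9,\qquad s_4=-\frac{l_0^3}{256}+\frac{11\,l_0l_1}{192}-\frac{l_2}8 .$$
Thus $L_4=l_4+3s_2l_3+(2s_3+s_2^2)l_2+s_4l_1$, that is,
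$$2304\,L_4=2304\,l_4-864\,l_0l_3-800\,l_1l_2+132\,(l_0^2l_2+l_0l_1^2)-9\,l_0^3l_1 .$$
In our case $L=3\coth r+\tanh r$. With $C=\coth R$ and $\tau=C^{-2}\in(0,1)$ we have
\begin{gather*}
l_0=C(3+\tau),\qquad l_1=C^2(1-\tau)(3-\tau),\qquad l_2=C^3(1-\tau)(3-\tau^2),\\
l_3=\tfrac13C^4(1-\tau)(9-3\tau+\tau^2-3\tau^3),\\
l_4=\tfrac13C^5(1-\tau)(9-6\tau+2\tau^3-3\tau^4).
\end{gather*}
Substitution gives
$$2304\,L_4=5C^5(1-\tau)^2\,(179\tau^3+93\tau^2+93\tau-333).$$
The cubic is increasing on $[0,1]$, with values $-333$ and $32$ at the end points. So it has exactly one zero in $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $D_R\subset M$ be one of the two tubes of Lemma \ref{radii}, and let $k\geq0$. By Proposition \ref{mainprop} and Lemma \ref{thick}, $D_R^{(k)}\Subset M\times\C^k$ is strictly pseudoconvex, and its Cheng--Yau solution is real analytic across the boundary.

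Since $u$ decreases with $r$, the boundary $\Sigma$ meets each ray in the fibres of the vector bundle $M\times\C^k$ once, transversally. So $\Sigma$ is diffeomorphic to the sphere bundle. For the tube around $\CP^2$ it is an $S^{2k+3}$-bundle over $\CP^2$, so it is simply connected and $\pi_2(\Sigma)=\mathbb Z$. For the tube around $S^5$ and $k\geq1$, the bundle $TS^5\oplus\R^{2k}$ is trivial, so $\Sigma\cong S^5\times S^{2k+4}$.

Suppose that an open subset of $\Sigma$ is spherical. The Chern--Moser tensor \cite{CM} is real analytic, so it vanishes identically, and all of $\Sigma$ is spherical. As $\Sigma$ is compact and simply connected, its developing map is a covering of the sphere, hence a diffeomorphism. This contradicts the description of $\Sigma$.

The tube around $\CP^2$, with $k=0$ and $k=1$, now proves (b).

For (a), take the tube around $S^5$ and $k=n-5\geq1$. Define
$$\Psi:M\times\C^k\to\C^6\times\C^{k-1}=\C^n,\qquad \Psi(z,w)=(e^{\epsilon w_1}z,\ w_2,\dots,w_k).$$
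The squares of the first six components add up to $e^{2\epsilon w_1}$. Hence $\Psi$ is injective on $\{|\epsilon w_1|<\pi/2\}$, and so biholomorphic from this set onto an open subset of $\C^n$. For small $\epsilon>0$ this set contains the closure of $D_R^{(k)}$. Put $D=\Psi(D_R^{(k)})$.

The pull-back of the standard volume form of $\C^n$ is $\chi\,\Omega\wedge dw_1\wedge\dots\wedge dw_k$, with $\chi$ holomorphic and nowhere zero. The Cheng--Yau solution of $D$ is therefore
$$\big(|\chi|^{2/(n+1)}(u-|w|^2)\big)\circ\Psi^{-1},$$
which is real analytic near $\overline D$.
\end{proof}

\begin{rmk}
For $m=2,3,4$ the recursion \eqref{rec} gives, respectively,
$$c_2=\tfrac34cd,\qquad c_3=\tfrac4{27}c^2d,\qquad c_4=-\tfrac5{768}cd\,(c^2+36d).$$
None of these vanishes when $c,d>0$. So $m=5$ is the first dimension in which Example \ref{ex1} contains an obstruction flat tube.
\end{rmk}

\section{Tubes over space forms and the proof of Theorem \ref{main2}}\label{sec4}

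For large $m$ we control the signs in \eqref{rec} instead of solving it.

\begin{prop}\label{signs}
Let $m\geq6$ and $m\equiv2\pmod4$. Then there are $\kappa\in\{1,0,-1\}$ and $R\in(0,r_{\sup})$ such that $L_m=0$ in Example \ref{ex1}.
\end{prop}

\begin{proof}
Regard $c_0=c$ and $c_1=d$ as independent variables. By \eqref{rec}, $c_k$ is a polynomial in $c$ and $d$. It is homogeneous of degree $k+1$ if $c$ has degree $1$ and $d$ has degree $2$.

First let $c=1$ and $d\to0^+$. By induction $c_k=O(d)$ for $k\geq1$, and
$$(k+1)c_{k+1}=\Big(2-\frac{(m-1)k}m\Big)c_k+O(d^2).$$
The factor is positive for $k=1,2$ and negative for $3\leq k\leq m-1$. So $c_m$ has the sign $(-1)^{m-3}=-1$ for small $d>0$.

Now let $d=1$ and $c\to0^+$. The term $c_1^2$ occurs in \eqref{rec} only for $k=2$, where its coefficient is zero. Hence, by induction, $c_k=O(c)$ for all $k\neq1$. For odd $k$ we get
$$(k+1)c_{k+1}=\Big(3-k-\frac{m-1}{m-k+1}\Big)c_{k-1}+O(c^2).$$
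The factor is positive for $k=1$ and negative for $k=3,5,\dots,m-1$. So $c_m$ has the sign $(-1)^{m/2-1}=+1$ for small $c>0$.

Therefore $c_m$ vanishes at some point with $c,d>0$. By homogeneity we may assume that $\kappa:=c^2-d$ is $1$, $0$ or $-1$. In each case $c=\sn'R/\sn R$ for some $R\in(0,r_{\sup})$, and \eqref{init} holds.
\end{proof}

The boundaries need no longer be simply connected, so we exclude sphericity by a local argument.

\begin{lem}\label{nonsph}
In Example \ref{ex1}, assume that $L_m=0$ and $k\geq1$. Then no open subset of $\de D_R^{(k)}$ is spherical.
\end{lem}

\begin{proof}
Otherwise the whole boundary is spherical, since it is connected and real analytic. Its open subset $\{w\neq0\}$ is the unit circle bundle of a Hermitian line bundle over $D_R\times\CP^{k-1}$. The curvature of this bundle gives the product of the Cheng--Yau metric $g$ and the Fubini--Study metric.

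By Webster \cite{We}, the Chern--Moser tensor of such a circle bundle is the Bochner tensor of the base. So the product is Bochner flat. In particular, the curvature tensor of $g$ satisfies $R(X,\bar X,X,\bar X)=|X|^2\,b(X,X)$ for some Hermitian form $b$. Since $g$ is Einstein, taking a trace shows that $b$ is a constant multiple of $g$. Thus $g$ has constant holomorphic sectional curvature.

The curve \eqref{curve} is the fixed set of the isometry which changes the signs of $z_2,\dots,z_m$. It is therefore totally geodesic and has constant curvature. Its metric is a constant multiple of $\psi\,|d\zeta|^2$, whose curvature is a nonzero constant multiple of
$$\frac1\psi\frac{d^2\log\psi}{dr^2}=\frac{d^2\psi}{dy^2}.$$
So $\psi$ is a quadratic polynomial in $y$. It is even, because $f$ is even. By \eqref{xV} and \eqref{expan} we get $a_1=0$. But $a_1=(m-1)c/m>0$, a contradiction.
\end{proof}

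\begin{proof}[Proof of Theorem \ref{main2}]
Take $\kappa$ and $R$ from Proposition \ref{signs}. Let $\Gamma$ be a discrete group of orientation preserving isometries which acts freely and cocompactly on the core $Y$. For $\kappa=1$ take the trivial group, and for $\kappa=0$ take $\mathbb Z^m$. For $\kappa=-1$ such groups exist by Borel \cite{Bo}.

The group $\Gamma$ acts freely and properly on $M$ and preserves $\Omega$ and $r$. The quotient $M'=M/\Gamma$ is homotopy equivalent to $Y/\Gamma$. It is Stein: by Lemma \ref{detlem}, a strictly plurisubharmonic exhaustion is given by $r^2$ if $\kappa\geq0$ and by $-\log\cos r$ if $\kappa=-1$.

The sum of $TM'$ and a trivial line bundle is the flat bundle associated with the action of $\Gamma$ on $\C^{m+1}$. By Deligne and Sullivan \cite{DS}, a flat complex vector bundle over a compact polyhedron becomes topologically trivial on a finite cover. After passing to a subgroup of finite index, we may thus assume that $TM'$ is stably trivial.

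Since $n\geq2m+1$, there is a proper holomorphic embedding $\iota:M'\to\C^n$. Its normal bundle is stably trivial and has rank $k=n-m>m$. As $M'$ has the homotopy type of an $m$-dimensional complex, the normal bundle is topologically trivial. By Grauert's Oka principle it is holomorphically trivial. By Cartan's Theorem B, a frame lifts to holomorphic maps $\nu_1,\dots,\nu_k:M'\to\C^n$. (See \cite{Fo} for these facts on Stein manifolds.)

For small $\epsilon>0$, the map
$$\Psi(z,w)=\iota(z)+\epsilon\,(w_1\nu_1(z)+\dots+w_k\nu_k(z))$$
is biholomorphic on a neighbourhood of the compact closure of $(D_R/\Gamma)^{(k)}$. Let $D$ be the image of this domain. It is homotopy equivalent to $Y/\Gamma$.

The function $u$ descends to the Cheng--Yau solution of $D_R/\Gamma$. By Proposition \ref{mainprop} and Lemma \ref{thick}, and as at the end of the proof of Theorem \ref{main1}, the Cheng--Yau solution of $D$ is real analytic across the strictly pseudoconvex boundary. By Lemma \ref{nonsph}, $\de D$ is nowhere spherical.

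Finally, closed manifolds of different dimensions are not homotopy equivalent. This gives the last assertion.
\end{proof}

\section{Rotation invariant domains in $\C^3$ and the proof of Theorem \ref{main3}}\label{sec5}

Let $D$ be as in Theorem \ref{main3}. Strict pseudoconvexity gives $A_0:=(-\log h(|z|^2))_{z\bar z}>0$ on the unit disc. Put
$$\Delta=A_0^{-1}\de_z\de_{\bar z},\qquad v=\Delta\log A_0-2,\qquad q=\Delta v-6v-\tfrac23v^2 .$$
Note that $v=0$ for the ball. We first derive a necessary condition for obstruction flatness.

\begin{prop}\label{hartogs}
If $\de D$ is obstruction flat, then the function
$$E=\Delta q-(2+v)q-3v^2-\tfrac29v^3$$
is constant.
\end{prop}

\begin{proof}
The Cheng--Yau solution $u$ is smooth up to the boundary. By uniqueness it is invariant under $U(1)\times U(2)$. Where $w\neq0$, write $\Phi=-4\log u$ as a function of $z$ and $t=\log|w|^2$. Set $y=\Phi_t$ and $\psi=\Phi_{tt}$. Equation \eqref{feff} becomes
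$$y\,(\psi\,\Phi_{z\bar z}-|\Phi_{tz}|^2)=64\,e^{\Phi+2t}.$$

Use $z$ and $x=1/(y+2)$ as independent variables, and put
$$G=x(\Phi-yt),\qquad A=G_{z\bar z},\qquad B=4x^3y\psi A .$$
The rules of the Legendre transformation give
$$G_x=\Phi+2t,\qquad G_{xx}=-\frac1{x^3\psi},\qquad A=x\Big(\Phi_{z\bar z}-\frac{|\Phi_{tz}|^2}{\psi}\Big),$$
where the derivatives of $\Phi$ are taken in the variables $(z,t)$. So the equation reads $B=256\,x^4e^{G_x}$. Differentiating its logarithm, we find
\begin{equation}\label{AB}
A_x=(\log B)_{z\bar z},\qquad 4B-xB_x=4(1-2x)A .
\end{equation}

At boundary points with $w\neq0$ we have $u_t\neq0$. Hence $x=u/(2u-4u_t)$ is a smooth defining function there. The functions $x^2\psi=-x_t$ and $G_z=(1-2x)u_z/u_t$ are smooth up to $x=0$, and $G_z=-(\log h)_z$ at $x=0$. Thus $A$ and $B$ have Taylor series
$$A\sim A_0\sum\alpha_kx^k,\qquad B\sim A_0\sum\beta_kx^k,\qquad \alpha_0=\beta_0=1 .$$
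Write $\log\sum\beta_kx^k=\sum\ell_kx^k$. Then \eqref{AB} says that $\alpha_1=v+2$ and, for $k\geq1$,
$$(k+1)\alpha_{k+1}=\Delta\ell_k,\qquad (4-k)\beta_k=4(\alpha_k-2\alpha_{k-1}).$$
We find in turn
\begin{gather*}
\ell_1=\beta_1=\tfrac43v,\qquad \alpha_2=\tfrac23\Delta v,\qquad \ell_2=\beta_2-\tfrac12\beta_1^2=\tfrac43q+4v-8,\\
\alpha_3=\tfrac49\Delta q+\tfrac43\Delta v,\qquad \beta_3=\tfrac{16}9\Delta q,\qquad \ell_3=\beta_3-\ell_1\ell_2-\tfrac16\ell_1^3 .
\end{gather*}
Hence $\ell_3-\frac83\ell_2=\frac{16}9E+\frac{64}3$.

The case $k=4$ gives $\alpha_4=2\alpha_3$, that is, $\Delta(\ell_3-\frac83\ell_2)=0$. So $E$ is harmonic on the disc. Being rotation invariant, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We pass to the momentum and the profile of the metric $A_0|dz|^2$. With $\rho=|z|^2$, put
$$s=-\frac{\rho\,h'(\rho)}{h(\rho)},\qquad \Theta(s)=\rho\,\frac{ds}{d\rho}.$$
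Then $ds/d\rho=A_0>0$, and $s$ ranges over $[0,\infty)$. From now on, primes denote derivatives in $s$. We have $\Theta(0)=0$, $\Theta'(0)=1$ and $\Theta>0$ for $s>0$. For radial functions $F$,
$$\Delta F=(\Theta F')',\qquad\text{and}\qquad \Theta''=2+v .$$

Near $\rho=1$, the function $1/s$ is a smooth coordinate, and $\Theta/s^2=-\rho\,d(1/s)/d\rho$ is smooth, with value $1$ at $\rho=1$. Hence $v$ and $q$ are smooth functions of $1/s$ which vanish at $s=\infty$. In particular $v^{(j)}=O(s^{-1-j})$ for all $j\geq0$.

By Proposition \ref{hartogs},
$$0=\Theta E'=\Theta\big(\Theta q'''+2\Theta'q''-v'\Delta v\big)=\big(\Theta^2q''-\tfrac12\Theta^2v'^2\big)' .$$
Since $\Theta(0)=0$, it follows that
\begin{equation}\label{convex}
q''=\tfrac12v'^2 .
\end{equation}
Thus $q$ is convex and tends to $0$, so $q\geq0$. At a positive maximum of $v$ on the disc we would have $\Delta v=q+6v+\frac23v^2>0$, which is impossible. As $v$ tends to $0$ at the boundary, we conclude that $v\leq0$.

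Substituting the definition of $q$ in \eqref{convex} gives
$$\Theta v''''+3\Theta'v'''=\tfrac56W,\qquad W:=v'^2-2vv''.$$
Since $W'=-2vv'''$, we obtain
$$\big(\Theta^3v'''W\big)'=\tfrac56\,\Theta^2W^2-2v\,\Theta^3(v''')^2 .$$
Both terms on the right are non-negative. The function $\Theta^3v'''W$ vanishes at $s=0$ and is $O(s^{-2})$ at infinity. So both terms vanish identically, and therefore $v\,v'''=0$ and $W=0$.

Now $(\Theta^3v''')'=\frac56\Theta^2W=0$ and $\Theta(0)=0$ give $v'''=0$. Hence $v$ is a polynomial tending to $0$, that is, $v=0$. Thus $\Theta=s+s^2$. Since $s\to\infty$ as $\rho\to1$, we get $s=\rho/(1-\rho)$, and so $h=h(0)(1-\rho)$.
\end{proof}

\appendix
\section{The proofs of Lemma \ref{exist} and Lemma \ref{analytic}}\label{app}

Throughout, $N=m+1$.

\begin{proof}[Proof of Lemma \ref{exist}]
With the initial conditions $f(0)=a$ and $f'(0)=0$, equation \eqref{ode} reads
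\begin{equation}\label{integral}
f'(r)=\Big(m\int_0^re^f\mu\Big)^{1/m}.
\end{equation}
Write $\mu(r)=r^{m-1}j(r^2)$, where $j$ is analytic and $j(0)>0$. For $f(r)=F(r^2)$, equation \eqref{integral} becomes
$$F(t)=a+\frac12\int_0^t\Big(m\int_0^1e^{F(\tau s^2)}j(\tau s^2)s^{m-1}ds\Big)^{1/m}d\tau .$$
The right side defines a contraction on the holomorphic functions with $|F-a|\leq\frac12$ on a small disc, locally uniformly in $a$. So there is an even analytic local solution $f_a$, depending continuously on $a$, with $f_a''(0)>0$.

For $r>0$ the equation is a regular analytic ordinary differential equation, and $f_a',f_a''>0$. By \eqref{integral}, the solution continues as long as it remains bounded.

Let $I$ be the set of those $a$ for which $f_a$ exists on $[0,R]$. This set is open. While $f_a\leq a+1$, equation \eqref{integral} gives $f_a'\leq C_0e^{a/m}$. Hence $I$ contains all sufficiently negative $a$.

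Let $a\in I$ and $R/2\leq r_1<R$. Integrating \eqref{energy}, we get $y^N\geq C_1(e^f-e^{f(r_1)})$ on $[r_1,R]$, with $C_1>0$ independent of $a$ and $r_1$. Therefore
$$R-r_1\leq\int_{f(r_1)}^\infty\big(C_1(e^\xi-e^{f(r_1)})\big)^{-1/N}d\xi=C_2\,e^{-f(r_1)/N}.$$
In other words,
$$a\leq f_a(r)\leq C_3-N\log(R-r)\qquad\text{on }[R/2,R),$$
uniformly for $a\in I$.

So $a_*=\sup I$ is finite. By this bound and continuous dependence, $f=f_{a_*}$ exists on $[0,R)$. Since $I$ is open, $a_*\notin I$. Hence the increasing convex function $f$ is unbounded, and $f,y\to+\infty$ as $r\to R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{analytic}]
The first equation of \eqref{system} is equivalent to
\begin{equation}\label{lin}
\frac d{dx}\big(x^{-N}(V-1)\big)=-x^{-N}L(r).
\end{equation}
Suppose that $V=1+a_1x+\dots+a_kx^k+o(x^k)$ for some $0\leq k\leq m$. This holds for $k=0$. The second equation of \eqref{system}, together with \eqref{defL}, gives
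$$L(r)=L_0+\dots+L_kx^k+O(x^{k+1}).$$
If $k<m$, integrating \eqref{lin} and using \eqref{defa} yields the same expansion of $V$ with $k+1$ in place of $k$. So we reach $k=m$. One more integration gives, for some constant $a$,
$$V=1+a_1x+\dots+a_mx^m-L_mx^N\log x+ax^N+O(x^{N+1}).$$
This proves \eqref{expan}.

Now let $L_m=0$. Put
$$V^0=1+a_1x+\dots+a_mx^m+ax^N,\qquad r^0=R-\int_0^x\frac{ds}{V^0(s)},$$
and write $V=V^0+x^N\xi$ and $r=r^0+x^N\eta$. Then $\xi,\eta\to0$ as $x\to0^+$. Because $L_m=0$, the function
$$H_1(x,\eta)=x^{-N}\Big(L(r^0+x^N\eta)-\sum_{k<m}L_kx^k\Big)$$
is holomorphic for $|\eta|<2$ and small $|x|$. So is
$$H_2(x,\xi)=\frac{\xi}{V^0\,(V^0+x^N\xi)}$$
for $|\xi|<2$ and small $|x|$.

The system \eqref{system} becomes $d\xi/dx=-H_1$ and $d(x^N\eta)/dx=x^NH_2$. Equivalently,
$$\xi(x)=-x\int_0^1H_1(sx,\eta(sx))\,ds,\qquad \eta(x)=x\int_0^1s^NH_2(sx,\xi(sx))\,ds .$$
For small $\epsilon$, the right sides define a contraction on pairs of continuous functions on $[0,\epsilon]$ bounded by $1$. They also define a contraction on pairs of holomorphic functions on $\{|x|<2\epsilon\}$ bounded by $1$. The fixed point of the second restricts to the fixed point of the first, which is $(\xi,\eta)$. Hence $V$ and $r$ are analytic at $x=0$.
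\end{proof}

\end{document}
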